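\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\newenvironment{proofc}{\begin{proof}[Proof of Claim]}{\end{proof}}
\newcommand{\ve}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\one}{\mathbf 1}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\phase}[1]{\bigskip\noindent\underline{\textsc{#1}}}

\begin{document}
\title{The Total Coloring Conjecture holds for large maximum degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that there is an absolute constant $\Delta_0$ such that every graph $G$ with $\Delta(G)\ge\Delta_0$ satisfies $\chi_T(G)\le\Delta(G)+2$. Nothing is assumed about the order or the minimum degree of $G$.
\end{abstract}

\section{Introduction}

All graphs here are finite and simple. In a \emph{total coloring} of a graph $G$, every vertex and every edge gets a color, and two elements that are adjacent or incident get different colors. The least possible number of colors is the \emph{total chromatic number} $\chi_T(G)$. The \emph{Total Coloring Conjecture} of Behzad~\cite{Beh} and Vizing~\cite{Viz68} says that $\chi_T(G)\le\Delta(G)+2$. The graph $K_{\Delta,\Delta}$ shows that this bound cannot be lowered for any $\Delta\ge1$.

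The conjecture is known for $\Delta(G)\le5$~\cite{Kos}, and for graphs whose degrees are large in terms of their order $n$. Hilton and Hind~\cite{HH} proved it for $\Delta(G)\ge 3n/4$. For fixed $\ve>0$ and large $n$, Dalal, McDonald and Shan~\cite{DMS} proved it for regular graphs of degree at least $(1+\ve)n/2$, and Henderschedt, McDonald and Shan~\cite{HMS} for all graphs of minimum degree at least $(1+\ve)n/2$. Chen, Folz and Shan~\cite{CFS} recently reached $\Delta(G)\ge(n-1)/2$ for large $n$. With no condition on $n$, Molloy and Reed~\cite{MR} proved that $\chi_T(G)\le\Delta(G)+10^{26}$ when $\Delta(G)$ is large, and Kilakos and Reed~\cite{KR} proved the fractional version of the conjecture. (The preprints \cite{HHJ} and \cite{Mur} announce the bound $\Delta(G)+4$ and the full conjecture, respectively. Later work such as \cite{CFS} treats the conjecture as open, and we use neither preprint.) We remove the condition on $n$ while keeping the conjectured bound.

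\begin{theorem}\label{main}
There is a constant $\Delta_0$ such that every graph $G$ with $\Delta(G)\ge\Delta_0$ satisfies $\chi_T(G)\le\Delta(G)+2$.
\end{theorem}

We do not compute $\Delta_0$, and we do not settle the conjecture for $6\le\Delta(G)<\Delta_0$.

In a $(\Delta+2)$-edge-coloring of a $\Delta$-regular graph, each vertex misses two colors. We want one of them to serve as the color of the vertex, and we call the other its \emph{spare} color. We build the color classes in small batches, by rounding fractional matchings. Giving a common color to nonadjacent vertices lets a small proportion of the vertices keep their spare colors to the end, and this is enough to finish on a reserved bipartite graph. The saving can fail only near a copy of $K_{\Delta+1}$ or $K_{\Delta,\Delta}$. Section~2 removes such pieces and reduces Theorem~\ref{main} to Theorem~\ref{reduced}. Section~3 gives two rounding lemmas whose errors do not depend on the order of the graph, and Section~4 proves Theorem~\ref{reduced}.

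Several ideas come from earlier work. Treating dense pieces separately, and repeating colors in sparse neighborhoods, follow Molloy and Reed~\cite{MRbook}. Limiting how often a color appears near a vertex follows Hind, Molloy and Reed~\cite{HMR}. Applying Edmonds' theorem after deleting a vertex color class goes back to~\cite{KR}. Our rounding is a local form of the swap rounding of Chekuri, Vondr\'ak and Zenklusen~\cite{CVZ}. Finishing on a bipartite graph is as in~\cite{FJ,HMS}, and the dense pieces are completed with a theorem of Chen, Folz and Shan.

\section{Reduction}

Throughout, $\Delta$ is sufficiently large, and
\[
k=\Delta+2,\quad L=\log\Delta,\quad \mu=L^9,\quad \theta=L^{-10},\quad \ve=L^{-40},\quad \ve_1=\ve^3 .
\]
We write $d_G(v,X)=|N_G(v)\cap X|$, and $\partial_GX$ for the number of edges with exactly one end in $X$. For a function $f$ on vertices, $f(X)=\sum_{v\in X}f(v)$. Edge-colorings are proper.

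\begin{theorem}\label{reduced}
Fix $0<c<1/10$ and let $\Delta$ be sufficiently large. Suppose we are given:
\begin{itemize}
\item a $\Delta$-regular graph $G$ and a graph $\Gamma$ with $\Delta(\Gamma)\le\Delta$, on the same vertex set $V$;
\item disjoint ordered pairs of isolated vertices of $\Gamma$, called \emph{twins}; a vertex of $V$ is a \emph{leader} unless it is the second member of such a pair;
\item a family $\mathcal C$ of disjoint sets of size at most $4\Delta$, each inducing minimum degree at least $0.9\Delta$ in $G$, and for each $C\in\mathcal C$ a function $w_C:V\to[0,1]$ with $w_C(V)\le\Delta$, supported on vertices that have a neighbor in $C$.
\end{itemize}
Assume that:
\begin{enumerate}[(a)]
\item if $|X|,|X'|\ge(1-\ve_1)\Delta$, then at least $\ve_1\Delta^2$ pairs $(u,v)\in X\times X'$ have $uv\notin E(\Gamma)$;
\item if $|X|\ge\Delta/2$ and $\partial_GX\le\ve_1\Delta^2$, then $X$ contains at least $(1+c)\Delta$ leaders and $\partial_\Gamma X\le\partial_GX/\ve$.
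\end{enumerate}
Then there are a proper coloring $\psi:V\to[k]$ of $\Gamma$, equal on twins, and a $k$-edge-coloring of $G$ in which each vertex $v$ misses $\psi(v)$. Moreover, for all $C\in\mathcal C$ and $i\in[k]$, at most $\mu$ vertices of $C$ miss $i$, and $w_C(\psi^{-1}(i))\le\mu$.
\end{theorem}

The reduction uses two known results. The second is the nearly complete case of the prescribed-palette theorem of Chen, Folz and Shan; take $\ell=3$ and $b=1/2$ in the cited statement.

\begin{theorem}[Vizing \cite{Viz64}, McDiarmid \cite{McD}]\label{vizing}
A graph of maximum degree at most $\Delta$ has a $(\Delta+1)$-edge-coloring whose color classes differ in size by at most one.
\end{theorem}

\begin{theorem}[Chen, Folz and Shan; see {\cite[Theorem 3.1]{CFS}}]\label{palette}
There is $\beta_0>0$ such that the following holds for large $k$. Let $H$ be a graph with sets $\mathcal P(v)\subseteq[k]$ such that $|\mathcal P(v)|=d_H(v)\ge(1-\beta_0)k$ for all $v$, and each color is absent from at most $\beta_0k$ of the sets. Suppose that either
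\begin{enumerate}[(i)]
\item $|V(H)|\le(1+\beta_0)k$ and each color lies in an even number of the sets, or
\item $H$ is bipartite with sides of size at most $(1+\beta_0)k$, and each color lies in equally many sets on the two sides.
\end{enumerate}
Then $H$ has an edge-coloring in which the set of colors at each vertex $v$ is $\mathcal P(v)$.
\end{theorem}

\begin{theorem}
Theorem~\ref{reduced} implies Theorem~\ref{main}.
\end{theorem}

\begin{proof}
Every graph of maximum degree $\Delta$ lies in a $\Delta$-regular graph, so let $G$ be $\Delta$-regular. Fix a small constant $\beta<\beta_0/10$ and put $c=\beta^3$.

\step{Step 1: Pieces and gadgets.}
A \emph{kernel of type I} is a nonempty set $K$ with $|K|\le(1+c)\Delta$ that induces minimum degree at least $(1-\ve)\Delta$. Its only \emph{side} is $K$. A \emph{kernel of type II} is a union of two disjoint nonempty \emph{sides} $K_1,K_2$ of size at most $\Delta$, where each vertex has at least $(1-\ve)\Delta$ neighbors in the other side. Fix a maximal family of disjoint kernels.

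If a vertex in none of these kernels has at least $(1-\beta)\Delta$ neighbors in one of their sides, we \emph{attach} it to that kernel. Each side accounts for at most $2\ve\Delta$ attached vertices. A \emph{piece} is a kernel together with its attached vertices. A piece of type II has parts $A\supseteq K_1$ and $B\supseteq K_2$, where an attached vertex is placed opposite to most of its neighbors. The \emph{inner} edges of a piece $C$ are the edges of $G[C]$ in type I, and the $A$--$B$ edges in type II. The other edges meeting $C$ are \emph{outer}. A kernel vertex has at most $\ve\Delta$ outer edges, and an attached vertex has at most $\beta\Delta$.

Put $t=2\lfloor(1-\beta/4)\Delta/2\rfloor$ and $t_0=\lceil3\ve\Delta\rceil$. Let $t'=t/2$ in type I and $t'=t$ in type II. Apply Theorem~\ref{vizing} to the inner edges within a kernel. In type II, direct the color classes from $K_1$ to $K_2$. In type I, pair up the classes and direct the resulting paths and cycles. In both cases we get edge-disjoint sets $M_1,\dots,M_{t'}$ of at least $\Delta-t_0$ arcs, each with distinct tails and distinct heads. Trim $M_j$ to $\Delta-t'$ arcs if $j\le t_0$, and to $\Delta-t_0$ arcs otherwise. Delete the edges of $M_j$, join a new vertex $x_j$ to its tails, and join a new vertex $y_j$ to its heads. Also join $x_j$ to $y_l$ whenever $\min(j,l)\le t_0$.

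Doing this for every piece gives a $\Delta$-regular graph $G'$. The \emph{gadget} $\widehat C$ consists of $C$ and its new vertices. It has at most $4\Delta$ vertices and induces minimum degree at least $(1-\beta)\Delta$. We shall use that
\begin{equation}\label{expand}
\text{a cut of $G'[\widehat C]$ with $e$ edges has $O(e/\Delta)$ vertices in its smaller part.}
\end{equation}
This is trivial if $e\ge c\Delta^2$, so let $e<c\Delta^2$. Each side of the kernel is joined to $t$ new vertices with density at least $1-2c$. Hence all but at most $100c\Delta$ vertices of this bipartite graph lie in one part of the cut. In type II, at least $\beta\Delta^2/5$ edges remain between $K_1$ and $K_2$, so this part is the same for both sides. The smaller part therefore has at most $\Delta/2$ vertices, and each of them lies on at least $0.4\Delta$ edges of the cut.

\step{Step 2: The graph $\Gamma$.}
Let $C$ have type I and kernel $K$. The complement of $G[C]$ has minimum degree at least $|C|-\Delta-1$, so it has a matching of size $\max(0,|C|-\Delta-1)$. The pairs of this matching and the remaining single vertices are the \emph{classes} of $C$. There are $\min(|C|,\Delta+1)$ classes. At least $(1-c-4\ve)\Delta$ vertices of $K$ are single. Choose a set $C^0$ of $\lfloor(1-2c)\Delta\rfloor$ of them so that each vertex outside $C$ with at least $\theta\Delta$ neighbors in $K$ has at least $c\theta\Delta/4$ neighbors in $K\setminus C^0$. A random choice works.

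All vertices of gadgets are \emph{free}, except those in the sets $C^0$. A non-free vertex outside a piece $C$ is \emph{heavy for $C$} if it has at least $\theta\Delta$ neighbors in the kernel of $C$. Heavy vertices lie in no piece. A piece has at most $2\ve\Delta/\theta$ heavy vertices, and a vertex is heavy for at most $1/\theta$ pieces.

Let $\Gamma$ be the graph on $V(G')$ in which two non-free vertices are adjacent if they are adjacent in $G$, lie in the same $C^0$, or are heavy for the same piece. Then $\Delta(\Gamma)\le\Delta$, and heavy vertices and gadget vertices have $\Gamma$-degree at most $(1-\theta^2)\Delta$. In each gadget of type II, form as many twins as possible between $A\cup\{y_j\}$ and $B\cup\{x_j\}$. Let $\mathcal C$ be the family of gadgets. For a piece $C$ with kernel $K$, let $w_{\widehat C}(x)=d_G(x,K)/(\theta\Delta)$ if $x\notin C$ is neither free nor heavy for $C$, and $w_{\widehat C}(x)=0$ otherwise.

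\begin{claim}
$G'$ and $\Gamma$ satisfy (a) and (b) of Theorem~\ref{reduced}.
\end{claim}

\begin{proofc}
Suppose that $X,X'$ violate (a). We may assume that both have size $\lceil(1-\ve_1)\Delta\rceil$. Delete from each set the vertices with at least $\sqrt{\ve_1}\Delta$ non-neighbors in the other. Each remaining vertex has at least $(1-3\sqrt{\ve_1})\Delta$ $\Gamma$-neighbors in the other remaining set. So it is neither heavy nor in a gadget, and $\Gamma$ agrees with $G$ on these vertices. If the remaining sets are disjoint, they form a kernel of type II. Otherwise their intersection is a kernel of type I. Both contradict maximality.

Now let $X$ be as in (b). By \eqref{expand}, the smaller parts that $X$ cuts from the gadgets have $O(\partial_{G'}X/\Delta)=O(\ve_1\Delta)$ vertices in total. If $X$ contains the larger part of some gadget, it has at least $1.9\Delta$ leaders. Otherwise remove all gadget vertices from $X$. More than $(1+c)\Delta$ vertices remain, all of them leaders: if not, deleting those with at least $\sqrt{\ve_1}\Delta$ neighbors outside the set would leave a new kernel of type I.

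The edges of $\Gamma$ that lie in $G'$ or within a set $C^0$ contribute $O(\partial_{G'}X)$ to $\partial_\Gamma X$. If $X$ separates two vertices that are heavy for $C$, then one of them is separated from the larger part of $\widehat C$, and so lies on at least $\theta\Delta/2$ edges of the cut in $G'$. There are $O(\partial_{G'}X/(\theta\Delta))$ such vertices. Hence $\partial_\Gamma X=O(\partial_{G'}X/\theta)$.
\end{proofc}

\step{Step 3: Coloring outside the pieces.}
Apply Theorem~\ref{reduced} to $G'$. Keep $\psi$ on the non-free vertices, and keep the colors of the edges of $G$ that are not inner. This is a proper partial total coloring of $G$. Call a color \emph{available} at $v\in C$ if it is on no outer edge at $v$ and on no non-free neighbor of $v$ outside $C$. In type II, let $b_i$ be the number of vertices of $A$ with no outer edge of color $i$, minus the same number for $B$. Then the following hold.
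\begin{enumerate}[({A}1)]
\item At most $2\ve\Delta$ colors are unavailable at a kernel vertex, and at most $2\beta\Delta$ at an attached vertex.
\item In each side of a kernel, each color is absent from the outer edges of at least $(1-\beta/3)\Delta$ vertices, and is available at $\beta\Delta/2$ or more of them.
\item In type II, $|b_i|\le\mu$, $\sum_ib_i=2(|A|-|B|)$ and $\sum_i|b_i|\le(4-\beta/3)\Delta$.
\end{enumerate}
Statement (A1) is clear. For (A2), consider the $t$ new vertices joined to the side. At most $\mu$ of them miss color $i$, and at most $4t_0$ are matched by $i$ to new vertices. The others are matched into the side, which gives the first assertion. At most one vertex heavy for $C$ has color $i$, and it has fewer than $(1-\beta)\Delta$ neighbors in the side. The other non-free vertices of color $i$ outside $C$ have at most $\mu\theta\Delta=o(\Delta)$ neighbors there in total. For (A3), note that $b_i$ is the number of vertices missing $i$ in $A\cup\{y_j\}$, minus the number in $B\cup\{x_j\}$, in the coloring of $G'$. Each vertex misses two colors, and the common color of two twins cancels. So $\sum|b_i|\le|\widehat C|+3\ve\Delta$.

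It remains to color the vertices of the pieces, and to give each of them a spare color $h(v)$, so that Theorem~\ref{palette} applies. We begin with a partial recoloring, described by \emph{requests}.

\step{Step 4: Requests.}
Let $C$ have type I. Let $O$ be the set of colors that are absent from the outer edges at an odd number of vertices of $C$. If $|C|\le\Delta$, choose $O'\subseteq O$ of size $\min(|O|,k-|C|)\le2\ve\Delta$. Otherwise put $O'=\emptyset$. Uncolor the vertices of $C^0$ whose colors are in $O'$, and let $C^1$ be the rest of $C^0$. The colors on $C^1$ are distinct. The number of uncolored classes is at least $|O'|$ and at most $\Delta+1-|C^1|\le3c\Delta$. Assign to these classes distinct colors that do not occur on $C^1$, including every color of $O'$.

A class $s$ with its assigned color $i$ is a request, which we serve at random as follows. Choose $u\in C^1$ uniformly, subject to $i$ being available at $u$ and $\psi(u)$ being available at all but $\sqrt\ve\Delta$ kernel vertices. By (A1) the second condition excludes $O(\sqrt\ve\Delta)$ vertices, so by (A2) there are at least $\beta\Delta/4$ choices. Then choose $w\in C^1\setminus\{u\}$ uniformly, subject to $\psi(u)$ being available at $w$ and $\psi(w)$ being available throughout $s$. There are at least $0.9\Delta$ choices. Give $u$, $w$, $s$ the colors $i$, $\psi(u)$, $\psi(w)$, respectively.

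Let $C$ have type II, with $a\le4\ve\Delta$ attached vertices. Call $C$ \emph{balanced} if $\sum|b_i|\le c\Delta/2$. From now on, giving a vertex the color $i$ or the spare color $i$ lowers $b_i$ by one if the vertex is in $A$, and raises it by one if the vertex is in $B$. Give the attached vertices distinct spare colors that are not on their outer edges, using colors with $b_i=0$ if $C$ is balanced. Let $m$ be the resulting value of $\sum|b_i|$. If $C$ is not balanced, then $c\Delta/3\le m\le(4-\beta/4)\Delta$, and we make no requests. If $C$ is balanced, then $a\le m\le c\Delta$, and we make $|b_i|$ requests for each color $i$. Such a request is served by giving $i$ to a uniformly random vertex at which it is available, in $K_1$ if $b_i>0$ and in $K_2$ if $b_i<0$.

Serve all requests independently. Two requests \emph{clash} if they choose the same vertex, or give the same color to the two ends of an outer edge. The expected number of requests that give a fixed vertex a fixed color is $O(\mu/\Delta)$. The expected number that choose a fixed vertex is at most $20c/\beta$. Hence, for a fixed request, the probabilities of its clashes sum to at most
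\[
\frac{40c}{\beta}+2\ve\Delta\cdot O(\mu/\Delta)+\frac{2\cdot2\beta\Delta}{0.9\Delta}<\frac18 .
\]
The second term accounts for the vertices chosen by the request. The third accounts for its class $s$, which has at most $2\beta\Delta$ outer edges and gets any given color with probability at most $1/(0.9\Delta)$. By the asymmetric Local Lemma \cite{MRbook}, we can serve all requests without a clash. The partial total coloring remains proper.

\step{Step 5: Finishing a piece of type I.}
All vertices of $C$ are now colored. Call a color \emph{odd} if an odd number of vertices of $C$ have it neither as their own color nor on an outer edge. Let $q$ be the number of odd colors. Summing over the vertices gives $q\equiv|C|\pmod2$. Also $q\le|C|$. If $|C|\ge\Delta+1$, this follows from the parity. If $|C|\le\Delta$ and $O'=O$, then every odd color occurs on a vertex of $C$. In the remaining case, none of the $k-|C|$ colors of $O'$ is odd.

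Form a list of length $|C|$ from the odd colors and two further copies of each of $(|C|-q)/2$ distinct colors. A vertex may take an entry as its spare color if that color is neither its own nor on one of its outer edges. By (A2) and the bound on outer edges, this relation has minimum degree greater than $|C|/2$, so it has a perfect matching. Let $\mathcal P(v)$ consist of all colors except the color of $v$, its spare color and the colors of its outer edges. Theorem~\ref{palette}(i) now colors the inner edges.

\step{Step 6: Finishing a piece of type II.}
We treat these pieces one at a time, always keeping the total coloring proper. Greedily give the attached vertices distinct colors. Reserve disjoint sets $P_1,P_2$ of $\lceil\sqrt\ve\Delta\rceil$ colors that occur on no vertex of $C$.

If $C$ is not balanced, repeat the following for as long as possible, with $i\notin P_1\cup P_2$: give an uncolored vertex of $K_1$ a color $i$ with $b_i>0$, or an uncolored vertex of $K_2$ a color $i$ with $b_i<0$. If a vertex of $K_1$ remains uncolored, then only $O(\sqrt\ve\Delta)$ colors still have $b_i>0$, and these $b_i$ sum to $O(\mu\sqrt\ve\Delta)=o(\Delta)$. The same applies to $K_2$. The positive and negative parts of $(b_i)$ each had size $m/2+o(\Delta)$ at the start. So we color at least $\min(m,2\Delta)-o(\Delta)\ge(m+a)/2$ vertices in this way.

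In both cases, color the rest of $K_j$ greedily from $P_j$, using each color at most $\lceil2/\sqrt\ve\rceil$ times. This is possible by the bound on outer edges. Coloring a vertex changes $\sum|b_i|$ by one, and at least $(m+a)/2$ vertices have lowered it. So now
\[
\sum_i|b_i|\le|C|-a=|K_1|+|K_2|,\qquad \sum_ib_i=|K_1|-|K_2|,\qquad |b_i|\le3/\sqrt\ve .
\]
Form a list for $K_1$ with $\max(b_i,0)$ copies of each color $i$, and a list for $K_2$ with $\max(-b_i,0)$ copies. The lists fall short of $|K_1|$ and $|K_2|$ by the same nonnegative number, so we can fill both with one set of distinct colors. A kernel vertex is incompatible with only $o(\Delta)$ entries. As in Step 5, we can therefore assign the entries as spare colors. Then every $b_i$ is zero, and Theorem~\ref{palette}(ii) colors the inner edges. This completes a total coloring of $G$ with $k$ colors.
\end{proof}

\section{Two rounding lemmas}

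From here on, $\tO(x)$ means $O(L^Ax)$ and $o^*(x)$ means $O(\Delta^{-a}x)$, for some absolute constants $A,a>0$. A family of functions or conditions is \emph{local} if each member involves $\Delta^{O(1)}$ vertices and each vertex is involved in $\Delta^{O(1)}$ members.

We often make independent random choices and impose a local family of conditions, each failing with probability smaller than any fixed power of $1/\Delta$. By the Lov\'asz Local Lemma, some outcome meets all the conditions, and we say that we \emph{fix} the choices. Unless another reason is given, the failure probabilities come from the inequalities of Hoeffding and Bernstein, which also hold for sampling without replacement.

For an edge weighting $x$, let $x(v)$ be the total weight at $v$, and call $y(v)=1-x(v)$ the \emph{deficiency} of $v$. The \emph{matching polytope} is the convex hull of the indicator vectors of the matchings.

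\begin{theorem}[Edmonds \cite{Edm}]\label{edmonds}
A weighting $x$ lies in the matching polytope if and only if $x\ge0$, $y\ge0$, and for every vertex set $X$ of odd size, $y(X)$ plus the weight of the edges leaving $X$ is at least $1$.
\end{theorem}

Given weightings $x_1,\dots,x_q$ with deficiencies $y_1,\dots,y_q$, a \emph{test} is an expression
\[
T=\sum_j\sum_{w\in N(v)}f_j(w)\,x_j(vw)\quad\text{(a \emph{star test} at $v$)}\qquad\text{or}\qquad T=\sum_j\sum_wf_j(w)\,y_j(w)\quad\text{(a \emph{hole test})},
\]
where the $f_j$ take values in $[0,1]$.

\begin{lemma}\label{round}
Let $x_1,\dots,x_q$, with $q\le\Delta$, lie in the matching polytope of a graph of maximum degree at most $\Delta$. For any local family of tests there are matchings $M_j$, contained in the support of $x_j$, such that every test in the family satisfies
\[
\big|\sqrt{T(M_1,\dots,M_q)}-\sqrt{T(x_1,\dots,x_q)}\big|\le L^3 .
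\]
\end{lemma}

\begin{proof}
Let $N$ be a large power of two. Replace each $x_j$ by the average of a list of $N$ matchings in its support, so that no test changes by more than $1$. We halve all lists repeatedly. Write $T_N$ for the value of $T$ at the averages when the lists have length $N$, and put $t=\log^2(N\Delta)$.

Pair up the matchings in each list. Choose $\ell=N\Delta^{O(1)}$ so that at most $\ell$ edges of listed matchings, counted with multiplicity, affect any one test. For each pair $M,M'$, divide every component of $M\triangle M'$ with more than $\ell$ edges into intervals of between $\ell$ and $2\ell$ edges. Delete one uniformly random edge of each interval from its matching. The number of deleted edges affecting a given test is a sum of independent indicators with mean at most $1$, so it exceeds $t$ with probability $e^{-\Omega(t)}$. Each such event shares choices with $(N\Delta)^{O(1)}$ others, so by the Local Lemma we can avoid all of them. Every component now has at most $4\ell$ edges.

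Next merge each pair into one matching. Keep $M\cap M'$, and on each component of $M\triangle M'$ keep the edges of $M$ or those of $M'$, according to a fair coin. The expectation of the merged matching is the average of the pair. A coin changes a star test through one edge at its center, and a hole test through the two ends of a path. So $(N/2)T_{N/2}$ is a nonnegative constant plus a sum of independent variables in $[0,2]$. Bernstein's inequality and the Local Lemma give an outcome in which
\[
|T_{N/2}-T_N|=O\big(t\sqrt{T_N/N}+t/N\big)
\]
for every test. Hence $|\sqrt{T_{N/2}}-\sqrt{T_N}|=O(t/\sqrt N)$. These bounds sum to $O(L^2)$ over all powers of two.
\end{proof}

The second lemma takes a sparse sample of a graph with almost exact degrees. Put
\[
\lambda=\lfloor\Delta^{1/10000}\rfloor,\qquad\Lambda=\lambda^4 .
\]

\begin{lemma}\label{sample}
Let $\lambda^{100}\le r\le\Delta$. Let $H$ be a graph on $V$ whose degrees lie in $[r/2,r]$ and differ by at most $\Lambda$. Let $S=S_1\cup\dots\cup S_\lambda$ have at most $2\lambda$ vertices in each neighborhood. For any local family of pairs $(v,f)$ with $f:N_H(v)\to[-1,1]$, there is a spanning subgraph $D$ of $H$ such that:
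\begin{enumerate}[(a)]
\item $f(N_D(v))=f(N_H(v))/\Lambda+\tO(\sqrt r)$ for every pair in the family;
\item for $X\in\{V,S_1,\dots,S_\lambda\}$, the function $\xi(w)=d_D(w,X)-d_H(w,X)/\Lambda$ satisfies $\xi(v)=\tO(1)$ and $\xi(N_H(v))=\tO(\sqrt{\lambda r})$ for all $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Edge-color $H-S$ by Vizing's theorem. Add fewer than $\Lambda$ empty classes and divide the classes into groups of $\Lambda$. Let $x_j$ be the average of the $j$th group. Every edge of $H-S$ has total weight $1/\Lambda$, and every vertex of $H-S$ has total deficiency at most $3$. Apply Lemma~\ref{round} with star tests for the positive and negative parts of each $f$, and with hole tests for single vertices and for the sets $N_H(v)\setminus S$. Put the resulting matchings, which are edge-disjoint, into $D$.

Independently for each $u\in S$, also put into $D$ a uniformly random set of $\lfloor d_H(u,V\setminus S)/\Lambda\rfloor$ edges from $u$ to $V\setminus S$. At most $2\lambda$ edges join $S$ to any one vertex, and at most $2\lambda r$ join $S$ to any one neighborhood. So we can fix these choices so that (a) and (b) hold.
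\end{proof}

\section{Proof of Theorem \ref{reduced}}

The proof has three phases. The construction phase reserves a bipartite graph and sets up the conditions to be maintained. The coloring phase completes $\lambda$ color classes at a time. The final phase absorbs the remaining edges into the bipartite graph. Put
\[
\gamma=\ve_1^3,\qquad\delta=\gamma/100,\qquad\eta=\lambda^{-1/3},\qquad\tau=\eta^{1/3},\qquad\Delta_B=\lfloor\Delta^{1/4}\rfloor .
\]
Thus $1/\delta=\tO(1)$, while $\eta$ and $\tau$ are $o^*(1)$. A \emph{unit} is a pair of twins or a vertex with no twin.

\phase{Construction Phase.}

\step{Step 1: The schedule.}
The number of unused colors will be $r+\Delta_B$. Here $r$ starts at $r_0=k-\Delta_B$ and drops by $\lambda$ in each \emph{batch}, until $r\le\Delta^{1/100}$. Let $r_1$ be a value of $r$ within $\lambda$ of $\delta\Delta$. A batch is \emph{early} if it starts with $r>r_1$, and \emph{late} otherwise. Only early batches color vertices. Let $\phi=1/(r_0-r_1)$ if $r>r_1$, and $\phi=0$ otherwise. Put $\rho=r/\Delta$ and $\sigma=\phi(r-r_1)$, and define
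\[
(\alpha,\omega)=\begin{cases}\big(\phi-\frac{\gamma}{2r},\ (1-\frac\gamma4)\rho\big)&\text{if }r>\Delta/2,\\[3pt]
\big(\phi,\ (1+2\delta)\rho+\frac\delta L\big)&\text{if }r\le\Delta/2.\end{cases}
\]
As $\phi\le(1+1.5\delta)/\Delta$, we always have
\begin{equation}\label{margin}
\omega/r-\alpha\ge\delta/(Lr).
\end{equation}
Define $\zeta$ by requiring that $\omega+\zeta$ starts at $1$ and drops by $\omega\lambda/r$ in each batch. Then $\zeta$ starts at $\gamma/4+o(\delta)$ and is constant while $r>\Delta/2$. It drops by at most $\gamma/8+2\delta$ when $r$ passes $\Delta/2$, and by $\delta\lambda/(Lr)$ in each later batch. So $\zeta$ never increases, and $2\delta\le\zeta\le\gamma$ throughout.

\step{Step 2: The reserved edges and vertices.}
Take a random bipartition of $V$, and a set $Q^*$ containing each vertex with probability $\Delta^{-0.1}$. Fix them so that each vertex has $\Delta/2\pm\Delta^{0.6}$ neighbors across the bipartition, at least $\Delta^{0.9}/3$ of which lie in $Q^*$, and has at most $2\Delta^{0.9}$ neighbors in $Q^*$ in all.

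Give each crossing edge the weight $\Delta_B/(\Delta/2-\Delta^{0.6})$. The weight at each vertex is then at least $\Delta_B$, with an excess of at most $5\Delta^{-0.15}$. Let each vertex remove this excess evenly from its crossing edges to $Q^*$. The weights stay nonnegative. The weight at a vertex is now exactly $\Delta_B$ outside $Q^*$, and lies in $[\Delta_B-1,\Delta_B]$ on $Q^*$. By the integrality of network flows, we can round the weights so that the total at each vertex, and its total to $Q^*$, are each rounded up or down. This gives a bipartite graph $B\subseteq G$ and a set $Q_0\subseteq Q^*$ with
\[
d_B(v)=\Delta_B-\one_{Q_0}(v),\qquad d_B(v,Q_0)=o^*(\Delta_B).
\]

Give the vertices independent uniform labels in $[0,1]$. Let $Z(t)$ be the set of vertices with label at most $t$, and put $Z'=Z(2\delta)\setminus Z(\delta)$. Fix the labels so that $Z'$ and each $Z(\zeta)$ meet every set $N_G(u)\cap N_G(v)$, with $u=v$ allowed, in the expected number of vertices $\pm\Delta^{0.6}$, and so that
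\begin{equation}\label{Bslack}
d_B(v,Z(\delta)\setminus Q_0)\ge\delta\Delta_B/2\quad\text{for all }v.
\end{equation}

\step{Step 3: Cores.}
Call $X$ \emph{closed} if $\Delta/2\le|X|\le\Delta/\delta^2$ and $\partial_GX\le\tau\Delta^2$.

\begin{claim}\label{cores}
There are disjoint sets of size $\tO(\Delta)$, called \emph{cores}, with the following properties. Each core $K$ contains a set $K^*$ of $\lceil(1+c/2)\Delta\rceil$ leaders. Each vertex of $K$ has $o^*(\Delta)$ neighbors outside $K$ in $G\cup\Gamma$. Each closed set contains all but $o^*(\Delta)$ vertices of some core.
\end{claim}

\begin{proofc}
Call $Y$ \emph{admissible} if $|Y|\ge\Delta/2$ and $\partial_GY\le\tau\Delta^2(1+4\delta^{-2}-4|Y|/\Delta)$. Take a maximal family of inclusion-minimal admissible sets whose pairwise intersections have fewer than $\Delta/2$ vertices.

A closed set $X$ is admissible, so it contains a minimal admissible set. Hence $|X\cap Y|\ge\Delta/2$ for some $Y$ in the family. Then $|Y\setminus X|<\Delta/4$, since otherwise $X\cap Y$ would be admissible. It follows that $|Y\setminus X|\Delta/2\le\partial_G(Y\setminus X)\le\partial_GX+\partial_GY$, so $|Y\setminus X|=\tO(\tau\Delta)$.

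For each $Y$ in the family, let its core consist of the vertices of $Y$ with at most $\sqrt\tau\Delta$ neighbors outside $Y$ in $G\cup\Gamma$. By hypothesis (b), this omits $\tO(\sqrt\tau\Delta)$ vertices and leaves enough leaders. A vertex in two cores would have nearly $\Delta$ neighbors in the intersection of the two sets $Y$, so the cores are disjoint.
\end{proofc}

\step{Step 4: The invariants.}
Consider the pairs $(X,X')=(N_G(a),N_G(b))$ with $ab\in E(G)$, and the pairs $(N_\Gamma(v),N_\Gamma(v))$ with $d_\Gamma(v)\ge(1-\ve_1)\Delta$. For each pair, hypothesis (a) gives a set $X_0\subseteq X$ of at least $\ve_1\Delta/2$ vertices $u$ such that $X'_u=X'\setminus N_\Gamma(u)$ has size at least $\ve_1\Delta/2$. Let $\mathcal F$ be the local family consisting of $w_C$ and $\one_C/4$ for $C\in\mathcal C$, and of the indicators of all the sets
\[
X_0,\quad X'_u,\quad N_G(v),\quad N_\Gamma(v),\quad N_G(v)\cap Z',\quad N_G(v)\cap Z(\zeta),\quad K^*,\quad N_\Gamma(v)\setminus K\ \ (v\in K).
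\]

At the start of a batch, $H$ is the graph of uncolored edges outside $B$, and $U$ is the set of uncolored vertices. The set $Y$ consists of the vertices that still have their spare color, and we maintain
\begin{equation}\label{degree}
d_H(v)=r-\one_U(v)-\one_Y(v).
\end{equation}
Initially $U=V$ and $Y=V\setminus Q_0$. A batch normally spends spare colors only in $W=Y\setminus Z(\zeta)$. It also makes a few \emph{repairs}, which spend spare colors in $Z'$. Let $Q$ consist of $Q_0$ and the vertices spent in repairs, so that $Y=W\cup(Z(\zeta)\setminus Q)$. Put $\omega_v=d_H(v,W)/r$. We maintain the following for all $f\in\mathcal F$ and all vertices $u\ne v$.
\begin{enumerate}[({I}1)]
\item $f(N_H(v))=\rho f(N_G(v))\pm\eta r$ and $f(N_H(u)\cap N_H(v))=\rho^2f(N_G(u)\cap N_G(v))\pm\eta r$.
\item $f(U)=\sigma(f(V)\pm\eta\Delta)$ and $f(U\cap N_H(v))=\sigma(\rho f(N_G(v))\pm\eta r)$.
\item $d_H(v,Q)\le\eta r$.
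\item $\omega_v=\omega\pm\delta/(4L)$.
\end{enumerate}
These hold initially, with $O(\Delta^{-0.1})$ in place of $\eta$ and $\delta/(4L)$. By (I1), each $C\in\mathcal C$ induces minimum degree at least $r/2$ in $H$. Double counting then gives, for every set $X$,
\begin{equation}\label{inC}
|X\cap C|\le8\Delta\max_vd_H(v,X)/r .
\end{equation}

\phase{Coloring Phase.}

\medskip
We describe one batch, and name its colors $1,\dots,\lambda$.

\step{Step 1: Coloring vertices.}
In a late batch, put $S=S_1=\dots=S_\lambda=\emptyset$. In an early batch, put each unit of $U$ into $S$ with probability $\lambda/(r-r_1)$. Fix $S$ so that $f(S)$ and $f(S\cap N_H(v))$ are within $\tO(\sqrt\lambda)$ of their means, for all $f\in\mathcal F$ and all $v$. By (I2),
\begin{equation}\label{Sfair}
f(S)=\phi\lambda f(V)\pm2\eta\lambda,\qquad f(S\cap N_H(v))=\phi\lambda\rho f(N_G(v))\pm2\eta\lambda .
\end{equation}
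In particular, every vertex has at most $2\lambda$ neighbors in $S$, in each of $H$ and $\Gamma$. Define $f_v(u)=\Delta|N_H(u)\cap N_H(v)|/(2r^2)$ for $u\ne v$, and $f_v(v)=0$. In an early batch, (I1) and \eqref{Sfair} give $f_v\le1$ and $f_v(S)\le\lambda$.

\begin{claim}\label{vertex}
In an early batch, $S$ has a partition into $\Gamma$-independent sets $S_1,\dots,S_\lambda$, not separating twins, such that:
\begin{enumerate}[({V}1)]
\item if $r>\Delta/2$, then for each $ab\in E(H)$, at least $\gamma\lambda$ of the $S_i$ contain distinct vertices $u\in N_H(a)$ and $v\in N_H(b)$;
\item each core meets all but $o^*(\lambda)$ of the $S_i$;
\item $f(S_i)\le L^8$ for all $i$, whenever $f$ is one of the functions $w_C$, $\one_C/4$, $f_v$.
\end{enumerate}
\end{claim}

\begin{proofc}
We color in three stages, and fix the random choices as we go. Each function in (V3) has $f(S)\le2\lambda$.

\emph{First stage.} For $i=1,\dots,\lambda$ in turn, activate each unit of $S$ that has not yet been activated, with probability $c/(10\lambda)$. A unit activated at time $i$ gets color $i$, unless a $\Gamma$-neighbor is activated at the same time. We may require that at most a $c/8$ fraction of each set considered below is ever activated, and that each color gets $f$-weight at most $L^2$.

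Take a pair $(X,X')$ from the construction phase, and intersect $X_0$ and the sets $X'_u$ with $S$. For a pair arising in (V1), also intersect them with $N_H(a)$ and $N_H(b)$, respectively. By \eqref{Sfair}, each of the resulting sets has at least $\ve_1\lambda/5$ vertices. Suppose that at time $i$ at most half of each has been activated. Expose $\lceil\ve_1\lambda/100\rceil$ of the remaining vertices of $X_0$. With probability $\Omega(\ve_1)$, exactly one of their units is activated, say that of $u$. Then with probability $\Omega(\ve_1)$ exactly one unexposed unit meeting $X'_u$ is activated, say that of $v\in X'_u$. With probability at least $1/2$, no $\Gamma$-neighbor of $u$ or $v$ is activated. So each color has conditional probability $\Omega(\ve_1^2)$ of appearing on such a pair $u,v$. By comparison with a binomial variable, we may require that at least $\gamma\lambda$ colors do so. This gives (V1).

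It also gives $\gamma\lambda$ repeated colors in $N_\Gamma(v)$ whenever $d_\Gamma(v)\ge(1-\ve_1)\Delta$. Such a vertex has at most $(1+2\delta)\lambda$ $\Gamma$-neighbors in $S$, and any other vertex has at most $(1-\delta)\lambda$. Hence, as we extend the coloring, the number of legal colors at a vertex always exceeds its number of uncolored $\Gamma$-neighbors in $S$ by at least $\delta\lambda$.

\emph{Second stage.} Put $a_t=(1-L^{-4})^{t-1}$. Assign each uncolored unit to round $t$ with probability $b_t=a_t/L^4$, except that the first $t$ with $a_t\le\delta/L^4$ is the last round and has $b_t=a_t$. There are at most $L^5$ rounds. Fix the assignment so that round $t$ contains at most $3b_t\lambda$ vertices of each $\Gamma$-neighborhood and has $f$-weight at most $3b_t\lambda$. Require also that a vertex with at least $\lambda/2$ $\Gamma$-neighbors in $S$ has at least $a_t\lambda/4$ of them in rounds $t$ and later. Then each unit of round $t$ has at least $\max(\delta,a_t/4)\lambda\ge L^4b_t\lambda/4$ legal colors when its round starts.

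In round $t$, each unit samples $\lceil L^2\rceil$ legal colors independently. Its neighbors in the round sample only an $O(L^{-2})$ fraction of its legal colors. The units that sample a given color have expected $f$-weight $O(L^{-2})$. So we can fix the samples so that every unit has a color sampled by no neighbor, which it takes, and every color gains $f$-weight at most $L^2$. After the last round, $S$ is properly colored.

\emph{Third stage.} For each core $K$, protect the activated vertices, and one leader of each color that occurs on the leaders of $K\cap S$. Call the other colors \emph{absent}. By \eqref{Sfair}, the unprotected vertices of $K^*\cap S$ outnumber the absent colors by at least $c\lambda/4$. Offer the absent colors to them by a uniformly random injection. A vertex accepts its offer, together with its twin if it has one, unless a $\Gamma$-neighbor has that color or is offered it.

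Such a neighbor lies outside $K$. So, given the offers in the other cores, each vertex would refuse only $o^*(\lambda)$ colors, by Claim~\ref{cores} and \eqref{Sfair}. The expected number of refusals in $K$ is thus $o^*(\lambda)$, and Azuma's inequality for random permutations bounds the deviation by $\tO(\sqrt\lambda)$. This gives (V2). The $f$-weight offered a given color is a sum of bounded independent terms, one for each core, with mean $O(1)$. We may require it to be at most $L^2$, and (V3) follows. The protected vertices preserve (V1).
\end{proofc}

Set $\psi=i$ on $S_i$.

\step{Step 2: Planning where spare colors are spent.}
Deleting $S_i$ from the uniform weighting $1/r$ of $H$ creates deficiency $d_H(w,S_i)/r$ at $w$. Property (V1) lets us cancel some of it. If $r>\Delta/2$, choose for each edge of $H$ exactly $\lceil\gamma\lambda\rceil$ of the colors given by (V1), and let $J_i$ be the set of edges for which $i$ is chosen. Otherwise put $J_i=\emptyset$. In an early batch, let $J_i'$ be the set of edges of $H$ that lie inside a core disjoint from $S_i$. In a late batch, put $J_i'=\emptyset$. Writing $Pf(v)=f(N_H(v))/r$, define
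\[
z_i=\frac{\one_{J_i}}{2r^2}-\frac{2\cdot\one_{J'_i}}{r\Delta},\qquad q_i(w)=\frac{d_H(w,S_i)}r-z_i(w),
\]
\[
\pi_i(v)=\frac{\omega_v}r-\alpha+Pq_i(v),\qquad p_i(w)=\frac1r\sum_{v\in N_H(w)}\frac{\pi_i(v)}{\omega_v}.
\]
Each end of an edge of $J_i$ has a neighbor in $S_i$, so $0\le q_i=O(\lambda/r)$. By \eqref{margin} and (I4),
\begin{equation}\label{floor}
\delta/(2Lr)+Pq_i\le\pi_i=O(\lambda/r).
\end{equation}
By \eqref{Sfair} and (V2), $\sum_iq_i(w)=\lambda\alpha+o^*(\lambda/r)$. Hence $\sum_i\pi_i(v)=(1+o^*(1))\lambda\omega_v/r$, and so $\sum_ip_i(w)=(1+o^*(1))\lambda/r$.

Partition $V$ at random into $\lambda$ parts. Let $W_i$ and $Z_i$ be the intersections of the $i$th part with $W$ and with $Z'\setminus Q$. By the invariants and \eqref{inC}, we can fix the partition so that, for all $i$, all $C\in\mathcal C$ and all $u,v$ (possibly equal),
\begin{gather}
d_H(v,W_i)=(1+o^*(1))\omega_vr/\lambda,\qquad|W_i\cap C|=O(\omega\Delta/\lambda),\label{Wi}\\
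|N_H(u)\cap N_H(v)\cap Z_i|=(\delta/\lambda)\big(|N_H(u)\cap N_H(v)|+\tO(\eta r)\big),\label{Zi}\\
\textstyle\sum_i\lambda p_i(W_i\cap N_H(v))=(1+o^*(1))\lambda\omega_v.\label{rate}
\end{gather}

\step{Step 3: Constructing fractional matchings.}
Put $H_0=H$. For $j=1,\dots,2\lambda$ in turn, we apply Lemma~\ref{sample} to $H_{j-1}$ to get a \emph{sample} $D_j$, and put $H_j=H_{j-1}-E(D_j)$. By part (b), the degrees of $H_j$ differ by $\tO(\lambda)$, so the lemma keeps applying. Each vertex loses $O(\lambda r/\Lambda)$ edges in all.

For each sample we impose part (a), after scaling, on every function for which it is used below. Each such function is known before that sample is taken, and together they form a local family. They include the indicators of the neighborhoods in earlier samples, so
\begin{equation}\label{cross}
|N_{D_j}(u)\cap N_{D_l}(v)|\le2r/\Lambda^2\qquad(j\ne l).
\end{equation}
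They also include the \emph{tracked functions}, namely $\one_Q$, $\one_Y$, and $f$, $f\one_{N_H(u)}$, $f\one_{U\setminus S}$ for $f\in\mathcal F$ and $u\in V$.

Put $s_j=(1-1/\Lambda)^{j-1}r/\Lambda$. For $X\in\{V,S_1,\dots,S_\lambda\}$, let $\xi_j$ be the function in Lemma~\ref{sample}(b) for $D_j$. Induction on $j$ gives
\begin{equation}\label{telescope}
\frac{d_{D_j}(w,X)}{s_j}=\frac{d_H(w,X)}r+\frac{\xi_j(w)}{s_j}-\sum_{l<j}\frac{\xi_l(w)}{\Lambda s_{l+1}} .
\end{equation}

Color $i$ uses the two samples $D=D_{2i-1}$ and $F=D_{2i}$. Write $s=s_{2i-1}$. Between taking $D$ and taking $F$ we choose a set $A_i$, disjoint from $S$ and from the earlier sets $A_j$. Put $R_i=S_i\cup A_i$.

\begin{claim}\label{frac}
We can choose $A_i$ and a weighting $x_i:E(D\cup F)\to[0,r^{-0.9}/2]$ such that:
\begin{enumerate}[({X}1)]
\item the deficiency $y_i$ is $1$ on $S_i$, is $(1+o^*(1))\lambda p_i$ on $W_i\setminus R_i$, and is $0$ elsewhere;
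\item all weight at a vertex of $A_i$ is on edges to $Z_i\setminus R_i$, and $L^8/2\le d_H(v,A_i)\le2L^8$ for all $v$;
\item at each $v\notin R_i$, we have $\sum_{e\ni v}|x_i(e)-\one_D(e)/s|\le1/\Lambda$;
\item every edge of $(D\cup F)-R_i$ has weight at least $1/(2\Lambda r)$.
\end{enumerate}
\end{claim}

\begin{proofc}
Write $H'=H_{2i-2}$ and $P'f(v)=f(N_{H'}(v))/r$. Note that $|P'f-Pf|=O(\lambda/\Lambda)\|f\|_\infty$.

\emph{The set $A_i$.} Moving the weight at a vertex $a$ onto its $D$-edges to $Z_i$ changes the deficiency of its neighbors by
\[
h_a=\frac{\one_{N_D(a)}}s-\frac{\one_{N_D(a)\cap Z_i}}{d_D(a,Z_i)} .
\]
Use Lemma~\ref{sample}(a) at $a$ for the sets $Z_i$, $N_{H'}(v)$ and $N_{H'}(v)\cap Z_i$. With \eqref{Zi}, it gives $d_D(a,Z_i)=(1+\tO(\eta))\delta s/\lambda$ and $P'h_a(v)=\tO(\eta/r)$. Summed over all $a$, each of the two terms of $h_a$ has $P'$-value $1+\tO(\eta)$. Hence $\sum_aP'h_a(v)=\tO(\eta)$ and $\sum_a|P'h_a(v)|=O(1)$. The vertices excluded from $A_i$ number $\tO(\lambda)$ in each neighborhood, so they contribute only $\tO(\lambda^2/s)$ to these sums.

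Put each other vertex into $A_i$ with probability $L^8/r$. Then $\sum_{a\in A_i}P'h_a(v)$ has mean $\tO(\eta/r)$, variance $\tO(\eta/r^2)$, and terms $\tO(\eta/r)$. So we can fix $A_i$ so that the degree bounds in (X2) hold and
\begin{equation}\label{plant}
\sum_{a\in A_i}P'h_a(v)=o^*(1/r)\quad\text{for all }v.
\end{equation}
Every neighborhood in $H$ now contains at most $3\lambda$ vertices of $R_i$.

\emph{A first weighting.} Put $\nu=\sigma+\zeta+r\alpha$. Give each edge $e$ of $D-R_i$ the weight
\[
(1-\Lambda^{-2}+\nu/r)/s+\Lambda z_i(e).
\]
For each $a\in A_i$, spread weight $1$ evenly over the $D$-edges from $a$ to $Z_i\setminus R_i$. For $w\notin R_i$, let $g(w)$ be $1-\Lambda^{-2}$ minus the weight at $w$. By \eqref{telescope}, $d_{D-R_i}(w)=s+O(\lambda)$. Using Lemma~\ref{sample}(a) for $z_i$, we get $\|g\|_\infty=\tO(\lambda\Lambda/r)$ and
\[
g(w)=1-\frac{d_D(w)}s+\frac{d_D(w,S_i)}s-\frac\nu r-z_i(w)+\sum_{a\in A_i}h_a(w)+o^*(1/r).
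\]
Put $g=0$ on $R_i$. Using the displayed formula on $R_i$ instead would change $P'g$ by only $o^*(1/r)$.

We now average with $P'$, using \eqref{telescope} with $j=2i-1$. Lemma~\ref{sample}(b) gives $P'\xi_j=\tO(\sqrt{\lambda/r})$, and $P'\xi_l=\tO(\lambda/\Lambda)$ for $l<j$. So the $\xi$-terms contribute $o^*(1/r)$. The invariants give $P(\one_U+\one_Y)(v)=\sigma+\zeta+\omega_v+O(\eta)$. With \eqref{degree} and \eqref{plant}, we obtain
\begin{equation}\label{average}
P'g=P\Big(\frac{\one_U+\one_Y-\nu}r+q_i\Big)+o^*(1/r)=\pi_i+o^*(1/r).
\end{equation}

\emph{Two corrections.} Now take the sample $F$, imposing Lemma~\ref{sample}(a) on $g$, on $\one_{W_i}$ and on $v\mapsto\pi_i(v)/\omega_v$. Give each edge of $F-R_i$ the weight $\Lambda^{-2}/s_{2i}$. The deficiency at $w\notin R_i$ becomes $g(w)+o^*(1/r)$, which may be negative.

Simultaneously, let each $w\notin R_i$ add this deficiency to its edges in $(D\cup F)-R_i$, with each $F$-edge getting $\Lambda$ times as much as each $D$-edge. The share of a $D$-edge is the reciprocal of $d_{D-R_i}(w)+\Lambda d_{F-R_i}(w)=\Lambda s+O(\lambda\Lambda)$. The weight at $v\notin R_i$ is now $1+\tilde\pi(v)$, where $\tilde\pi(v)$ is the amount added by the neighbors of $v$. Since $F$ is a sample of $H'-E(D)$,
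\[
\tilde\pi(v)=\frac{g(N_D(v))+\Lambda g(N_F(v))}{\Lambda s}+o^*(1/r)=\frac{g(N_{H'}(v))}{\Lambda s}+o^*(1/r).
\]
By \eqref{average} and \eqref{floor}, $\tilde\pi(v)=(1+o^*(1))\pi_i(v)>0$.

Finally, let each $v\notin R_i$ remove $\tilde\pi(v)$ evenly from its $F$-edges to $W_i\setminus R_i$. By \eqref{Wi} there are $(1+o^*(1))\omega_vr/(\lambda\Lambda)$ such edges. Call the result $x_i$. Outside $R_i$, the deficiency of a vertex is exactly the amount removed by its neighbors. This is zero outside $W_i$, and at $w\in W_i\setminus R_i$ it is
\[
(1+o^*(1))\frac{\lambda\Lambda}r\sum_{v\in N_F(w)\setminus R_i}\frac{\pi_i(v)}{\omega_v}=(1+o^*(1))\lambda p_i(w).
\]
This proves (X1). The two corrections change any edge by $\tO(\lambda\Lambda^2/r^2)$, and change the edges at any vertex by $\tO(\lambda\Lambda/r)$ in total. All weights are $\tO(\lambda\Lambda/r)$. As $r\ge\lambda^{100}$, the other assertions follow.
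\end{proofc}

\step{Step 4: Checking the odd sets.}

\begin{claim}\label{odd}
Each $x_i$ lies in the matching polytope.
\end{claim}

\begin{proofc}
Suppose that an odd set $X_1$ violates Theorem~\ref{edmonds}. Then $X_1$ avoids $S_i$, has at least three vertices, and spans weight greater than $(|X_1|-1)/2$. The bound on the edge weights gives $|X_1|\ge r^{0.9}$.

Put $X=X_1\setminus A_i$. Less than one unit of weight leaves $X_1$, and each vertex gets weight $o(1)$ from $A_i$. So $|X|\ge|X_1|/2$. By (X4), $\partial_{D\cup F}X\le2\Lambda r+3\lambda|X|$. The second correction removed $\tO(\lambda^2\Lambda/r^2)$ from each edge, so
\[
1>y_i(X)\ge\tilde\pi(X)-\tO(\lambda^2\Lambda/r^2)\,\partial_FX .
\]
With \eqref{floor}, this gives
\begin{equation}\label{small}
\pi_i(X)\le1+o^*(1),\qquad|X|\le3Lr/\delta,\qquad\partial_{D\cup F}X=O(\Lambda r).
\end{equation}

We next show that few edges of $H$ leave $X$. Write $\mathbf A$ for adjacency matrices, and put $\mathbf E=\Lambda\mathbf A_F-\mathbf A_{H_{2i-1}}$. Lemma~\ref{sample}(a), applied to the sets $N_D(v)$, shows that all entries of $\mathbf E\mathbf A_D$ are $\tO(\Lambda\sqrt r)$. By \eqref{small}, $\|\mathbf A_D\one_X-s\one_X\|_1=O(\Lambda r)$. Multiplying by $\mathbf E$, we see that all entries of $\mathbf E\one_X$ are $\tO(\Lambda^2\sqrt r)$. Therefore
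\begin{equation}\label{Hclosed}
\sum_{u\in X}d_H(u,X)\ge\Lambda\sum_{u\in X}d_F(u,X)-\tO(\Lambda^2\sqrt r)|X|\ge(1-O(\lambda^{-3}))\,r|X| .
\end{equation}
By (I1), $\|\mathbf A_H\one_X\|_2^2\le r|X|+(r^2/\Delta+\eta r)|X|^2$. Comparing this with \eqref{Hclosed} by the Cauchy--Schwarz inequality gives
\begin{equation}\label{size}
(1/\Delta+\eta/r)|X|\ge1-o^*(1).
\end{equation}
In a late batch, $\pi_i\ge(1+2\delta)/\Delta+\delta/(2Lr)$. Then \eqref{size} gives $\pi_i(X)\ge1+\delta$, contrary to \eqref{small}.

So the batch is early, and \eqref{size} gives $|X|\ge\Delta/2$. By (I1), the matrix $(\mathbf A_H-\rho\mathbf A_G)^2$ has entries $O(\eta r)$ off the diagonal and $O(\Delta)$ on it. Hence $\one_X^{\mathsf T}(\mathbf A_H-\rho\mathbf A_G)\one_X=\tO(\sqrt\eta\Delta^2)$. With \eqref{Hclosed}, this shows that $\partial_GX=\tO(\sqrt\eta\Delta^2)$. Thus $X$ is closed, and it contains all but $o^*(\Delta)$ vertices of a core $K$.

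We claim that $q_i(X)\ge1-o^*(1)$. If $K\cap S_i=\emptyset$, the edges of $J'_i$ alone contribute at least $2-o^*(1)$. Otherwise take $u\in K\cap S_i$, and let $X'$ be the set of vertices of $X$ with an $H$-neighbor in $S_i\setminus\{u\}$. Every edge of $J_i$ inside $X$ has an end in $X'$. Therefore
\[
q_i(X)\ge\frac{d_H(u,X)+|X'|}r-\frac{2r|X'|+\partial_HX}{2r^2}\ge1-o^*(1).
\]
By \eqref{Hclosed}, $(Pq_i)(X)\ge q_i(X)-o^*(1)$. Now \eqref{floor} gives $\pi_i(X)\ge1+\delta/(4L)-o^*(1)$, again contrary to \eqref{small}.
\end{proofc}

\step{Step 5: Rounding and repairing.}
Apply Lemma~\ref{round} to $x_1,\dots,x_\lambda$, with the local family of tests used in this step and the next. The matchings $M_1,\dots,M_\lambda$ are edge-disjoint, and $M_i$ misses every vertex of $S_i$.

An \emph{accident} is a pair $(v,i)$ such that $M_i$ misses $v$ although $y_i(v)=0$. A hole test that counts accidents has value zero before rounding. So there are at most $L^6$ accidents within distance three of any vertex, or of any $C\in\mathcal C$. Likewise, a star test of value $o(1)$ shows that the matchings together use at most $2L^6$ edges from any vertex to any one set $A_i$.

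We repair the accidents one at a time. For an accident $(v,i)$, property (X2) gives $a\in N_H(v)\cap A_i$ such that $va$ is in none of the current matchings, and $a$ is still covered by an original edge $az$ of $M_i$. Then $z\in Z_i\setminus R_i$. Replace $az$ by $av$ in $M_i$, and add $z$ to $Q$. The repairs change $\tO(1)$ edges at each vertex, and add $\tO(1)$ vertices of each neighborhood to $Q$.

Now $M_i$ misses only $S_i$ and some vertices of $(W_i\cup Z_i)\setminus S_i$. Remove the latter vertices from $Y$, remove $S$ from $U$, and give $M_i$ the color $i$. The sets $W_i\cup Z_i$ are disjoint subsets of $Y$, so \eqref{degree} holds with $r-\lambda$ in place of $r$.

Suppose that the batch is early. By (V3), $\pi_i=O(L^8/\Delta)$ outside $S_i$, and so $p_i=O(L^8/(\omega\Delta))$. By \eqref{Wi} and (V3), $y_i(C)=O(L^8)$ for each $C\in\mathcal C$. A hole test now shows that $O(L^8)\le\mu$ vertices of $C$ miss color $i$, repairs included.

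\step{Step 6: Restoring the invariants.}
In this step, $H$, $Y$ and $Q$ refer to the start of the batch. A vertex lies in at most one set $R_i$. By (X3) and Lemma~\ref{sample}(a), the star test at $v$ for a tracked function $f$ has value $(\lambda/r)f(N_H(v))+O(1)$ before rounding. So the neighbors that $v$ loses in the batch have $f$-weight
\begin{equation}\label{loss}
(\lambda/r)f(N_H(v))+\tO(\sqrt\lambda).
\end{equation}
By (X1), \eqref{rate} and a hole test, $(1+o^*(1))\lambda\omega_v$ vertices of $N_H(v)$ leave $Y$.

Two kinds of overlap must be bounded. Apart from repairs, if $u$ and $v$ both lose the neighbor $w$, then $uw\in M_i$ for some $i$, and $vw$ lies in a sample of another color. By \eqref{cross} and (X3), the star test at $u$ that counts such edges has value $O(1)$. If $v$ loses $w$ and $w$ also leaves $Y$, then $vw$ lies in some sample. The hole test that counts such $w$ has value $O(\lambda r/\Lambda)\cdot\tO(\lambda^2/r)=o(1)$. So each overlap has size $\tO(1)$.

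By \eqref{loss} and the choice of $S$, each quantity in (I1) and (I2) is therefore multiplied by the same factor as its main term, up to an additive $\tO(\sqrt\lambda)$. Similarly, $d_H(v,Q)$ is multiplied by $1-\lambda/r$, up to the same error. Divide the accumulated error by $r$ in (I1) and (I3), and by $\sigma\Delta$ or $\sigma r$ in (I2). In one batch this quotient grows by at most $\tO(\sqrt\lambda/r)$ in the first case, and by at most $\tO(\sqrt\lambda/(r-r_1))$ in the second. Both bounds sum to $\tO(\lambda^{-1/2})=o(\eta)$ over the relevant batches. The last early batch takes $S=U$, after which (I2) is trivial. Thus (I1)--(I3) persist.

For (I4), put $e_v=d_H(v,Y)-(\omega+\zeta)r$. By (I1) and (I3), $\omega_v=\omega+e_v/r+O(\eta)$. The batch replaces $d_H(v,Y)$ by $(1-\lambda/r)d_H(v,Y)-\lambda\omega_v+o^*(\lambda)$. By the definition of $\zeta$, it replaces $e_v$ by $(1-2\lambda/r)e_v+o^*(\lambda)$. The $o^*$ term is uniform over the batches, since it was derived from (I1)--(I4) as stated. As $\sum\lambda/r\le L$, we have $e_v=o^*(r)$ throughout, and (I4) persists.

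\phase{Final Phase.}

\step{Step 1: Coloring $H\cup B$.}
All vertices are now colored, $r\le\Delta^{1/100}$, and $r+\Delta_B$ colors are unused. Add $r-d_H(v)$ temporary pendant edges to $H$ at each $v\in V$, and put $m=4r\lceil L^2\rceil$. Let each edge sample $\lceil L^2\rceil$ colors independently from $m$ of the unused colors. It takes its first sample that no adjacent edge has sampled, or its first sample if there is no such one. The second case has probability at most $2^{-L^2}$, and by symmetry the color of each edge is uniform.

Fix a color $j$ and a vertex $v$. The number of incidences between $N_B(v)$ and edges of color $j$ depends on the samples of $O(\Delta_Br^2)$ edges, each of which changes it by $O(r)$. The same holds if we count only edges of $H$. By Azuma's inequality, we can fix a proper coloring in which all these numbers are within $\tO(r^2\sqrt{\Delta_B})$ of their means.

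We extend the $m$ color classes into $B$ one at a time. For color $j$, call a vertex \emph{required} if it has no edge of color $j$, pendant or not. Let $B_j$ be the uncolored part of $B$, without the vertices that have an edge of $H$ of color $j$. Each vertex has at most
\[
\Delta_B(1-r/m)+\tO(r^2\sqrt{\Delta_B})
\]
required neighbors in $B$. The vertices of $Z(\delta)\setminus Q_0$ are still in $Y$, so they have degree $r-1$ in $H$. By \eqref{Bslack}, the minimum degree of $B_j$ is at least
\[
(\Delta_B-1)(1-r/m)+\frac{\delta\Delta_B}{2m}-m-\tO(r^2\sqrt{\Delta_B}).
\]
The second quantity exceeds the first. By Hall's theorem, the required vertices on either side can be covered by a matching of $B_j$. By the Mendelsohn--Dulmage theorem, one matching covers all of them. Give it color $j$.

Discard the pendant edges. Each vertex $v$ now sees at least $m-(r-d_H(v))$ of the $m$ colors, and all of $H$ is colored. So the uncolored part of $B$ has maximum degree at most $\Delta_B+r-m$. K\"onig's theorem colors it with the remaining colors. We have a $k$-edge-coloring of $G$ in which each $v$ misses $\psi(v)$.

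\step{Step 2: Equalizing the colors not used on vertices.}
It remains to bound, for each of the last $r_1+\Delta_B$ colors, the number $n_i(C)$ of vertices of $C\in\mathcal C$ that miss it. Take $Y$ and $Q$ at the time $r=r_1$. By \eqref{degree}, a vertex misses at most one of these colors, and misses none unless it lies in $Y\cup Q$. At that time $\omega+\zeta=O(\delta)$, so \eqref{inC} gives $|(Y\cup Q)\cap C|=O(\delta\Delta)$. Thus the average of $n_i(C)$ over these colors is $O(1)$.

Recolor the edges that have these colors, with the same colors, so as to minimize $\sum_C\sum_in_i(C)^2$. Suppose that $n_i(C)\ge n_j(C)+3$. Within each member of $\mathcal C$, pair as many vertices missing $i$ but not $j$ as possible with vertices missing $j$ but not $i$. Start at an unpaired vertex of $C$ that misses $i$ but not $j$, and follow its $(i,j)$-alternating path. Whenever a path ends at a paired vertex, continue from its partner. The walk stops at an unpaired vertex. Swap $i$ and $j$ on all paths traversed.

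The changes at paired vertices cancel. The change at the first vertex lowers the sum of squares. The change at the last vertex does not raise it, since that vertex is either outside every member of $\mathcal C$ or of the majority kind in its member. This contradicts minimality. Hence $n_i(C)=O(1)\le\mu$ for these colors. The early colors were treated in Step 5 of the coloring phase, and (V3) gives $w_C(\psi^{-1}(i))\le\mu$. This proves Theorem~\ref{reduced}, and with it Theorem~\ref{main}.\qed

\end{document}
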